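\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}

\title[Triangulations by orthoschemes]{The normal fan and the triangulation of a polyhedron by orthoschemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every compact polyhedron, of any dimension, has a face-to-face triangulation by orthoschemes, and hence one without obtuse dihedral angles. In the last section we triangulate spherical and hyperbolic polyhedra by orthoschemes as well.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a \emph{euclidean complex} of dimension $d$, that is, a polyhedral complex whose cells are convex euclidean polytopes glued isometrically along faces (see \cite{RS} for the elementary facts on subdivisions). The basic example is a compact polyhedron in $\R^d$, convex or not. A \emph{triangulation} of $M$ is a simplicial complex which subdivides each cell linearly. Thus its simplices always meet face to face.

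A simplex is an \emph{orthoscheme} if its vertices can be ordered so that the edges $v_0v_1,v_1v_2,\dots,v_{k-1}v_k$ are mutually orthogonal. An orthoscheme has no obtuse dihedral angle. The \emph{nonobtuse triangulation problem} asks whether every polyhedron has a triangulation with no obtuse dihedral angle. It comes from the finite element method, where this condition guarantees the discrete maximum principle \cite{BKKS}.

We answer it in all dimensions (Theorem \ref{main}): \emph{every finite euclidean complex has a triangulation by orthoschemes.} More precisely, there are a triangulation and a function $f$ on its vertices such that
\begin{equation}\label{pot}
|u-v|^2=|f(u)-f(v)|\qquad\text{for every edge } uv.
\end{equation}
The proof is an induction on $d$. It bounds the number of simplices in terms of the shapes of the cells, but gives no practical estimate.

In the last section we deduce that finite spherical and hyperbolic complexes, with compact cells, also have triangulations by orthoschemes.

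The proof has some resemblance to the computation by De Concini and Procesi \cite{DP} of the volume of the root spherical simplex. They tile the space by the $\ell+1$ cones generated by all but one of the extended simple roots, which form the normal fan of an alcove. Since the volume is multiplicative for orthogonal products, this tiling supports an induction. Condition \eqref{pot} also passes to orthogonal products. A similar tiling appears, for an arbitrary simplex, when we pass from any subdivision of the simplex to its normal fan through such products (Lemma \ref{prism}). This lets us join two unrelated triangulations along a wall, and we then cut $M$ into cones and pieces which are nearly products.

In dimension two the problem was solved by Burago and Zalgaller \cite{BZ} for surfaces and by Baker, Grosse and Rafferty \cite{BGR} for polygons; see also \cite{Bi}. In higher dimension, Bern, Chew, Eppstein and Ruppert \cite{BCER} treat finite point sets, with no prescribed faces, and further special cases are surveyed in \cite{BKKS}. We know of no published existence theorem for general polyhedra with $d\ge3$. One cannot ask for acute simplices, since the $d$-cube has no acute triangulation for $d\ge 4$ \cite{KPP}. If the face-to-face requirement is dropped one obtains the weaker question of Hadwiger \cite{H}, for which we refer to \cite{T} (dimension five) and \cite{L} (signed decompositions).

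Some of our tools are borrowed. Centred paraboloids are a way of writing weighted well-centred triangulations \cite{G,VHGR}. The horizontal sections in Lemma \ref{prism} are versions of Edelsbrunner's mixed complex \cite{E}. The straightening of curved simplices goes back to Whitehead \cite{W}.

\subsection{The main lemma}
For the induction we must allow infinite complexes, not necessarily locally finite. Continuity is always meant cell by cell. All constants may depend on the dimension.

Let $C\ge1$. A function $f$ on the vertices of a simplicial complex \emph{has bound $C$} if $|f|\le C$ and $|f(u)-f(v)|\ge1/C$ on every edge. It is a \emph{potential} if it satisfies \eqref{pot}. If a potential takes the values $f_0<\dots<f_k$ on a simplex, the vertices have the same mutual distances as the points $\sum_{m\le i}\sqrt{f_m-f_{m-1}}\,e_m$ of $\R^k$. So the simplex is an orthoscheme.

A euclidean simplicial complex has \emph{distortion at most $K$} if each simplex is the image of a regular unit simplex under a $K$-bilipschitz affine map. We are going to prove the following statement.

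\medskip\noindent
$(T_d)$ \emph{For every $K$ there is $C$ such that every euclidean simplicial complex of dimension at most $d$ and distortion at most $K$ has a triangulation with a potential of bound $C$.}
\medskip

A \emph{paraboloid} on a euclidean complex is a continuous function $\phi$ which on each cell is $|x|^2$ plus an affine function. On a simplicial complex it is determined by its values at the vertices, and these are arbitrary. We call $\phi$ \emph{centred, with bound $C$}, if $|\phi|\le C$ and on each cell $F$ the minimum is attained at a point $c_F$ at distance at least $1/C$ from the relative boundary. Then
\begin{equation}\label{centre}
\phi(x)=|x-c_F|^2+\phi(c_F)\qquad (x\in F),
\end{equation}
and for $G\subset F$ the point $c_G$ is the orthogonal projection of $c_F$ on $G$. The \emph{derived subdivision} is the barycentric subdivision with vertices $c_F$.

The simplices carrying a centred paraboloid of bound $C$ form, with their paraboloids, a compact family. So on a simplicial complex such a paraboloid stays centred, with bound $2C$, when its vertex values and the edge lengths change by less than some amount depending only on $C$.

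\begin{lemma}\label{open}
\emph{(1)} If $\phi$ is centred with bound $C$, then $c_F\mapsto\phi(c_F)$ is a potential of bound $C^2$ on the derived subdivision.

\emph{(2)} For every $C$ there are $\e>0$ and $C'$ with the following property. Let $f$ have bound $C$, and give each edge $uv$ a length whose square is within $\e$ of $|f(u)-f(v)|$. Then these lengths define a euclidean complex, on which the paraboloid with vertex values $f^2/4C$ is centred with bound $C'$.
\end{lemma}
\begin{proof}
For (1), put $x=c_G$ in \eqref{centre}.

For (2), by compactness it suffices to treat a single simplex with $\e=0$. Write its points as $v_0+\sum t_i(v_i-v_{i-1})$, with $1\ge t_1\ge\dots\ge t_k\ge0$, and put $f_i=f(v_i)$, in increasing order. Then
$$\phi=\frac{f_0^2}{4C}+\sum_i(f_i-f_{i-1})\Big(t_i^2-t_i+t_i\frac{f_i+f_{i-1}}{4C}\Big).$$
The minimum is at $t_i=\frac12-\frac{f_i+f_{i-1}}{8C}$. These numbers lie in $[\frac14,\frac34]$ and decrease strictly, so they give an interior point.
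\end{proof}

Let $P$ be an $\ell$-simplex with a centred paraboloid. The $\ell+1$ vectors $c_G-c_P$, for $G$ a facet, satisfy one positive relation. As in \cite{DP}, the cones generated by all but one of them tile the space. Placed at $c_P$, they cut out of $P$ the stars of its vertices in the derived subdivision. The next lemma joins this fan to an arbitrary centred subdivision of $P$.

\begin{lemma}\label{prism}
Let $T$ be a euclidean simplicial complex with a centred paraboloid $\phi$. Let $T^*$ be its derived subdivision and $T'$ any triangulation of $T$. Let $\phi^*$ and $\phi'$ be centred paraboloids on $T^*$ and $T'$, and suppose all three paraboloids have bound $C$. There are $L$ and $C'$, depending only on $C$, such that $T\times[0,L]$ has a polyhedral subdivision with a centred paraboloid of bound $C'$ which restricts to $(T',\phi')$ at height $0$ and to $(T^*,\phi^*)$ at height $L$.
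\end{lemma}
\begin{proof}
For $P$ in $T$, the prism $P\times[0,L]$ is the cone with apex $(c_P,L)$ over $P\times0\cup\partial P\times[0,L]$. Hence $T\times[0,L]$ is triangulated by the joins $\sigma*\tau$ and their faces, where
$$\tau=[c_{G_0},\dots,c_{G_k}],\qquad G_0\subset\dots\subset G_k,$$
lies at height $L$, and $\sigma\subset G_0$ is a simplex of $T'$ at height $0$. We write the points of the join as $z=((1-t)x+ty,\,tL)$, with $x\in\sigma$, $y\in\tau$ and $0\le t\le1$.

On $\tau$ set $\psi(y)=|y-c_{G_0}|^2-\phi(c_{G_0})$. Since $\tau$ is orthogonal to $G_0$,
\begin{equation}\label{pyth}
|x-y|^2=\phi(x)+\psi(y)\qquad(x\in G_0,\ y\in\tau).
\end{equation}
This also shows that the definitions of $\psi$ agree on faces, so $\psi$ is a bounded paraboloid on $T^*$. Fix $0<\kappa<\frac14$, depending only on $C$, so small that the paraboloids
$$A=\frac{\phi'-\kappa\phi}{1-\kappa}\ \text{ on }T',\qquad B=\frac{\phi^*-\kappa\psi}{1-\kappa}\ \text{ on }T^*$$
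are centred with bound $2C$. Define $\Phi_s=L^2(t-s)^2+\Psi_s$, where
$$\Psi_s=(1-t)\big[(1-s)A(x)+(s-t)\phi(x)\big]+t\big[sB(y)+(t-s)\psi(y)\big].$$
By \eqref{pyth},
$$\Psi_s=(1-t)\big[(1-s)A+s\phi\big](x)+t\big[sB+(1-s)\psi\big](y)-t(1-t)|x-y|^2,$$
while $|z|^2=(1-t)|x|^2+t|y|^2-t(1-t)|x-y|^2+L^2t^2$. Thus $\Phi_s-|z|^2$ is affine on each join, and $\Phi_s$ is a paraboloid.

We now let $L$ grow; the implied constants depend only on $C$. The function
$$\Phi_\kappa-\Phi_{1-\kappa}=L^2(1-2\kappa)(2t-1)+O(1)$$
is affine on each join. Its zero set cuts the join into a lower and an upper part, and meets each segment from $x$ to $y$ once, at $t=\frac12+O(L^{-2})$. On this subdivision take the paraboloid
$$\Phi=\min(\Phi_\kappa,\Phi_{1-\kappa})-L^2\kappa^2.$$
It equals $\phi'$ for $t=0$ and $\phi^*$ for $t=1$. It remains to find its minima on the lower parts, the upper parts and the sections.

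At the minimum of $\Phi_\kappa$ on a join we have $t=\kappa+O(L^{-1})$, and for such $t$
$$\Psi_\kappa=(1-\kappa)^2A(x)+\kappa^2B(y)+O(L^{-1}).$$
So this minimum lies in the lower part, and its coordinates $x,y$ tend to the centres of $A$ on $\sigma$ and of $B$ on $\tau$. The upper part is treated in the same way. On the section $\Phi_\kappa$ equals the average of $\Phi_\kappa$ and $\Phi_{1-\kappa}$. Since $\Psi_s$ is affine in $s$, there we have, up to a constant,
$$\Phi=L^2(t-\tfrac12)^2+\Psi_{1/2}=\tfrac14\big(A(x)+B(y)\big)+O(L^{-2}),$$
and again $x,y$ tend to the two centres. For a fixed large $L$, all the minima are therefore uniformly far from the boundaries of their cells.
\end{proof}

\subsection{Meshes}
Let $D\subset\R^n$ be a simple polytope with rational vertices. A \emph{complex over $D$} is a polyhedral complex $X$ with a map to $D$ which takes each cell affinely and bijectively onto a face. An object on $X$ is \emph{smooth} if it is smooth on each cell, compatible with restriction to faces, and each of its derivatives is bounded independently of the cell.

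A \emph{metric} is a smooth riemannian metric $g$ which is $K$-bilipschitz to that of $\R^n$ for some $K$. We then say that it has distortion at most $K$. A \emph{diffeomorphism} of $X$ is a smooth map with smooth inverse which takes each cell onto itself.

Let $h=1/N$, with $N$ an integer, and write $\ell(uv)$ for the $g$-length of a straight edge. A \emph{mesh} of size $h$, bound $C$ and error $\e$ is a triangulation of $X$ with a function $f$ of bound $C$ such that
$$\big|\,h^{-2}\ell(uv)^2-|f(u)-f(v)|\,\big|\le\e\qquad\text{for every edge }uv.$$
We call $(X,g)$ \emph{$C$-good} if, for each $\e>0$, it has such meshes for all small $h$, and \emph{good} if it is $C$-good for some $C$.

The \emph{flat metric} of a triangulation is the one with edge lengths $\ell(uv)/h$. For a mesh of small error it has bounded distortion, and hence differs from $h^{-2}g$ by a factor $1+O(h)$.

\begin{lemma}\label{secant}
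Let $\theta$ be a homeomorphism of a simplicial complex onto a polyhedral complex, such that the preimage $Z_P$ of each cell $P$ is a finite subcomplex. Let $\theta'$ be affine on simplices and map each $Z_P$ into $P$. Suppose that on every top simplex of every $Z_P$ the map $\theta'$ is nondegenerate and induces the same orientation as $\theta$. Then $\theta'$ is a homeomorphism.
\end{lemma}
\begin{proof}
By induction, $\theta'$ maps $\partial Z_P$ homeomorphically onto $\partial P$. The linear homotopy to $\theta$ shows that it has degree one. So it is onto $P$, and a generic point has exactly one preimage. At an interior point of $Z_P$ the local degree is positive, so $\theta'$ is open there. Hence interior points go to interior points. Two of them with the same image would give an open set of points with two preimages.
\end{proof}

We apply this to simplices of size $h$ and bounded shape, mapped by smooth embeddings with bounds independent of $h$. For small $h$, the affine maps with the same vertices satisfy the hypothesis and change lengths by a factor $1+O(h)$. We call this \emph{straightening}. In the same way we may move the vertices of a mesh, within their open cells, by a small multiple of $h$. In particular, being $C$-good is invariant under diffeomorphisms, and under replacing $D$ by a diffeomorphic polytope.

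\begin{lemma}\label{basic}
\emph{(1)} For every $C$ there are $\e>0$ and $C'$ such that a complex which has meshes of bound $C$ and error $\e$ for all small $h$ is $C'$-good.

\emph{(2)} Let $(X_1,g_1)$ and $(X_2,g_2)$ be $C$-good, and let $\rho_1,\rho_2:X_1\times X_2\to[1/K,K]$ be smooth. Then $X_1\times X_2$, with the metric $\rho_1^2g_1+\rho_2^2g_2$, is $2K^2C$-good.

\emph{(3)} If $(T_k)$ holds, every complex over $D$ of dimension at most $k$, with a metric of distortion at most $K$, is $C$-good with $C$ depending only on $D$ and $K$.
\end{lemma}
\begin{proof}
(1) Give the mesh its flat metric, and apply part (2) and then part (1) of Lemma \ref{open}.

(2) Order the vertices of each simplex by $f_1$ or $f_2$, and triangulate the products of simplices by the chains in the product order. Put $f=\rho_1^2f_1+\rho_2^2f_2$. Along an edge the increments of $f_1$ and $f_2$ do not have opposite signs, and the $\rho_i$ change by $O(h)$. The claim follows from the theorem of Pythagoras.

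(3) Fix a triangulation of $D$. Its $N$-th edgewise subdivision \cite{F}, enlarged $N$ times, has simplices in a finite list independent of $N$. Lift it to $X$, give it the flat metric and apply $(T_k)$.
\end{proof}

Any interval is $4$-good: divide it into equal parts of length $ah$, with $1\le a\le2$, and let $f$ be alternately $0$ and $a^2$. We need one more example.

\begin{lemma}\label{hex}
There is a good plane domain $\Omega$ which is a hexagon with smooth curved sides and six right angles.
\end{lemma}
\begin{proof}
Put $y_0=\tan(\pi/12)$ and $u_0=\sqrt3y_0-y_0^2/2$. The curved triangle
$$\Sigma=\{0\le y\le y_0,\ \ \sqrt3\,y\le x\le u_0+y^2/2\}$$
has angles $\pi/6$ at the origin, $\pi/2$ at $(u_0,0)$ and $\pi/4$ at the third vertex. Let $\Omega$ be the union of its twelve images under the group generated by the reflections in its straight sides.

The functions $u=x-y^2/2$ and $v=ye^x$ are coordinates on $\Sigma$ with orthogonal gradients. Both have positive derivative along the side $x=\sqrt3y$. After reparametrizing each of them, $\Sigma$ becomes the triangle $0\le v\le u\le1$ with a metric $\rho_1^2du^2+\rho_2^2dv^2$. Use the same mesh on the two coordinate intervals in the proof of Lemma \ref{basic}(2). The diagonal is then a union of edges, so we get a mesh on $\Sigma$. Reflect it, together with its function $f$, and straighten.
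\end{proof}

\subsection{Cutting and gluing}
In this section we assume $(T_{d-1})$. Let $Y$ be a complex of dimension less than $d$ over $D_0$, and let $I$ be a compact interval with coordinate $t$. Let $g$ be a metric of distortion at most $K$ on $Y\times I$. The letter $c$ denotes constants depending only on $D_0$ and $K$.

The facets $Q\times I$ of a cell $P\times I$ are called \emph{lateral}. The \emph{defect} of a function at a point is the supremum of the absolute values of its derivatives along the unit normals of the lateral facets through that point, in all cells. The defect of $t$ vanishes where its level set is orthogonal to these facets.

\begin{lemma}\label{defect}
\emph{(1)} Suppose $t$ has defect at most $\e>0$ on $Y\times J$, with $J\subset I$ closed. Then there is a smooth vector field $V$, tangent to every cell $P\times I$, with $Vt=1$ and $|V|\le c$, whose angle with the gradient of $t$ in each such cell is at most $c\e$ on $Y\times J$.

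\emph{(2)} For every $\delta>0$ there is a smooth function $u$ with $|u|,|\partial_tu|\le\delta$ and $|du|\le c$ such that $t+u$ has defect at most $\delta$. If $g$ does not depend on $t$, we can take $u$ independent of $t$. If moreover $t$ has defect zero near a closed set $E\subset D_0$, we can take $u=0$ near $E$.
\end{lemma}
\begin{proof}
(1) Take $z\in D_0\times I$, and let $F\times I$ be the smallest face of this form containing $z$. Choose a small neighbourhood of $z$ meeting only the lateral facets through $z$, and missing $D_0\times J$ if $z$ does. A cell $P\times I$ which meets this neighbourhood has a unique face over $F\times I$. On the cell take the constant vector $\nabla t/|\nabla t|^2$, computed at $z$ within that face. These choices are compatible. The normals of the lateral facets through $z$ are a uniformly independent basis of the normal space of the face. So if $z\in D_0\times J$, our vector is within an angle $c\e$ of the gradient in $P\times I$. Now use a partition of unity on $D_0\times I$.

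(2) We correct $t$ over the faces of $D_0$, in order of increasing dimension $k$. Suppose $t'$ has $|dt'|\le c$ and defect at most $\delta'>0$ over the $(k-1)$-skeleton.

Let $F$ be a $k$-face, and let $\lambda_i$ be the affine functions defining the facets through $F$. Choose vectors $e_i$ with $d\lambda_j(e_i)=\delta_{ij}$, and write the points near $F$ as $w+\sum\lambda_ie_i$, with $w$ in the affine span of $F$. Then $e_i$ is tangent to a $(k+1)$-face $F_i\supset F$. In a cell over $F_i\times I$, let $\nu_i$ be the component of $e_i$ orthogonal to $F\times I$, and put $a_i(w,t)=dt'(\nu_i)$. The defect over the interior of $F$ is comparable to the supremum of the $|a_i|$, and $|a_i|\le c\delta'$ near $\partial F$.

Choose a cutoff $\beta$, compactly supported in the interior of $F$, such that $(1-\beta)|a_i|\le c\delta'$. Choose a cutoff $\chi$ equal to $1$ near $0$. For small $r$, subtract from $t'$ the function
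$$\beta(w)\,\chi(|\lambda|/r)\sum_i\lambda_i\,a_i(w,t).$$
It is well defined and compatible with faces: a face of $D_0$ meeting its support contains $F$, and contains $F_i$ unless $\lambda_i$ vanishes on it. It vanishes on $F\times I$ and near the rest of the $k$-skeleton, and it replaces $a_i$ by $(1-\beta)a_i$. Its values and its $t$-derivative are $O(r)$, and its differential is at most $c+O(r)$.

Doing this for all $k$-faces, we get defect at most $c\delta'$ over the $k$-skeleton. For $k=0$ we may start with $\delta'$ as small as we like. The last two assertions follow from the formula.
\end{proof}

Now let $X$ be a complex of dimension at most $d$ over $D$. A \emph{cut} is the section $D_0$ of $D$ by a rational hyperplane $t=0$ which misses the vertices. It divides $X$ into two complexes $X_1$, $X_2$ meeting in a complex $Y$ over $D_0$. We fix a smooth product neighbourhood $D_0\times I$ of the cut, with second coordinate $t$, so that $Y\times I\subset X$.

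\begin{lemma}\label{glue}
Given $D_0$, $C$ and $K$, there are $\e>0$ and $C'$ with the following property. Suppose $X_1$ and $X_2$ are $C$-good, $g$ has distortion at most $K$ on $Y\times I$, and $t$ has defect at most $\e$ on $Y$. Then $X$ is $C'$-good. The same constants serve for any finite number of disjoint cuts of this kind.
\end{lemma}
\begin{proof}
Take meshes $S_1$, $S_2$ of size $h=1/N$ and small error on $X_1$, $X_2$. Choose a large integer $m$, depending only on $D_0$, $C$, $K$, and divisible by the denominators of the vertices of $D_0$. Move each vertex lying on $Y$, within its open cell, to a nearest point of $(mN)^{-1}\Z^n$. The displacement is at most $ch/m$, so we still have triangulations to which Lemma \ref{open}(2) applies.

Give $S_i$ its flat metric. By Lemma \ref{open} we obtain a centred paraboloid $\phi_i$ on $S_i$,and then a centred paraboloid $\phi_i^*$ on the derived subdivision $S_i^*$.

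Let $T_i$ be the restriction of $S_i$ to $Y$. The intersections of simplices of $T_1$ and $T_2$ form a subdivision of $Y$. Its cells, enlarged $N$ times, are translates of polytopes in a finite list independent of $N$. So its barycentric subdivision, with the flat metric, has bounded distortion. By $(T_{d-1})$ it has a triangulation $T'$ with a potential $f'$ of bound $C_1$, where $C_1$ depends only on $D_0$, $C$, $K$.

All these flat metrics agree up to a factor $1+O(h)$. Hence the vertex values $f'^2/4C_1$ define a centred paraboloid $\phi_i'$ on $T'$ for the flat metric of each $T_i$. Apply Lemma \ref{prism} to $T_i$, with $\phi_i$, $\phi_i^*$ and $\phi_i'$, and attach the resulting prism $Y\times[0,L]$ to $S_i^*$ at height $L$. The union carries a centred paraboloid, so its derived subdivision $Z_i$ has a potential of bound $C_2$. Both $L$ and $C_2$ depend only on $D_0$, $C$, $K$.

At height $0$, both $Z_1$ and $Z_2$ are derived subdivisions of $T'$. Corresponding vertices differ by $O(h)$ in the flat metrics, and so do the potentials there. We adjust those of $Z_2$ to agree with those of $Z_1$ and glue. We get a complex $Z$ with a function of bound $2C_2$.

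It remains to place $Z$ in $X$. Take $V$ from Lemma \ref{defect}(1) with $J=\{0\}$, normalize it to length one near $Y$, and cut it off inside $Y\times I$. Let $\gamma_s$ be its flow, and suppose $X_1=\{t\le0\}$. Map $X_1$ by $\gamma_{-Lh}$, map $X_2$ by $\gamma_{Lh}$, and map the double prism $Y\times[-L,L]$ by $(y,s)\mapsto\gamma_{sh}(y)$. This is a homeomorphism onto $X$ which multiplies lengths by $h$, with relative error at most $c\e+O(h)$. After straightening we have a mesh of bound $2C_2$ and error at most $cC_2\e+O(h)$. For $\e$ small, Lemma \ref{basic}(1) applies.

With several cuts we insert all the prisms at once.
\end{proof}

\begin{lemma}\label{slab}
Given $D_0$ and $K$, there are $\e>0$ and $C$ such that $Y\times[0,1]$ is $C$-good for every metric of distortion at most $K$ for which $t$ has defect at most $\e$ on the two ends.
\end{lemma}
\begin{proof}
Choose a cutoff $\chi(t)$ vanishing near $0$ and $1$, such that $t$ has defect at most $2\e$ wherever $\chi\ne1$. Take $u$ from Lemma \ref{defect}(2), with $\delta$ small compared with $\e$ and $1/\max|\chi'|$. Then
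$$d(t+\chi u)=(1-\chi)\,dt+\chi\,d(t+u)+\chi'u\,dt,$$
so $t+\chi u$ has defect at most $3\e$. Also $(y,t)\mapsto(y,t+\chi u)$ is a $c$-bilipschitz diffeomorphism. We may therefore assume that $t$ has defect at most $3\e$ everywhere.

Take $V$ from Lemma \ref{defect}(1), with $J=[0,1]$, and divide $[0,1]$ into short intervals $[a,b]$ with rational ends. Parametrize $Y\times[a,b]$ by the flow of $V$ from $Y\times a$. If the intervals are short enough, the metric is within a factor $1+c\e$ of
$$g|_{Y\times a}+|V|^2dt^2.$$
By parts (3) and (2) of Lemma \ref{basic}, the latter metric is $c$-good. Its meshes are meshes of error $c\e$ for $g$. So, for $\e$ small, part (1) shows that $Y\times[a,b]$ is $c$-good, with a constant independent of the number of intervals. Now apply Lemma \ref{glue} to all the cuts at once.
\end{proof}

\subsection{The triangulation of $M$}

\begin{theorem}\label{main}
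The statement $(T_d)$ holds for every $d$. In particular every finite euclidean complex has a triangulation by orthoschemes.
\end{theorem}
\begin{proof}
The second assertion follows from the first, applied to any finite triangulation. The case $d=0$ is trivial, so we assume $(T_{d-1})$. Let $M$ be simplicial, of dimension at most $d$ and distortion at most $K$. It suffices to find a triangulation with a potential of some bound. Indeed, if the least possible bounds were unbounded for fixed $K$, a disjoint union would give a contradiction.

Let $X$ be the barycentric subdivision of $M$. It is a complex over the $d$-simplex $\Delta$, with barycentric coordinates $\lambda_0,\dots,\lambda_d$: the barycentres of the $j$-simplices go to the $j$-th vertex. For each $j$ put
$$p=\sum_{i<j}(j-i)\lambda_i,\qquad q=\sum_{i>j}(i-j)\lambda_i,\qquad s=p+q,$$
omitting $j$ from the notation. We remove small balls around the vertices of $X$, show that the rest is good, and finally fill in the balls.

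\smallskip
\emph{Step 1. Coordinates near the vertices.}
Let $v$ be the barycentre of a $j$-simplex $F$. The tangent cone of $M$ at $v$ is the orthogonal product $\Gamma^-\times\Gamma^+$ of the vector space parallel to $F$ and the normal cone. In a cell of $X$ containing $v$, with vertices $v_i$, write
$$x=\sum_{i<j}\lambda_i(v_i-v),\qquad y+y'=\sum_{i>j}\lambda_i(v_i-v),$$
with $y$ orthogonal and $y'$ parallel to $F$. Then $(x,y)$ identifies the star of $v$ with a neighbourhood of the origin in $\Gamma^-\times\Gamma^+$. The vector $y'$ is a piecewise linear function of $y$, and the identity map $X\to M$ reads $(x,y)\mapsto(x+y',y)$.

Call a cutoff \emph{slow} if its derivatives with respect to the logarithms of its variables are small enough in terms of $K$. Take a slow cutoff $\chi(s)$, equal to $1$ near $0$ and to $0$ for $s\ge\frac14$. Near each $v$ replace the identity map by
$$(x,y)\mapsto\big(x+(1-\chi(s))y',\,y\big).$$
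Since $|y'|=O(s)$, for fixed $y$ this differs from the identity by a map with small Lipschitz constant. So we still have a homeomorphism $X\to M$, which preserves the simplices of $M$ and is a smooth embedding of bounded distortion on each cell of $X$. Where $\chi=1$, it induces the product metric in the coordinates $(x,y)$.

Inside this region we precompose with two diffeomorphisms of $X$ having disjoint supports:
$$(x,y)\mapsto\Big(\big(\tfrac p{|x|}\big)^{\chi_1(p,q)}x,\ \big(\tfrac q{|y|}\big)^{\chi_1(p,q)}y\Big),\qquad
(x,y)\mapsto\big(\tfrac s{|(x,y)|}\big)^{\chi_2(s)}(x,y).$$
Here $\chi_1$ is slow, compactly supported in $p,q>0$, and equal to $1$ on a small disc $U$. The cutoff $\chi_2$ is slow, compactly supported in $s>0$, and equal to $1$ near a rational number $s_0$ smaller than $p$ and $q$ on $U$. The three ratios depend only on directions and are bounded above and below. So in the coordinates $(\log p,\log q)$, respectively $\log s$, these maps differ from the identity by maps with small derivative, and they are indeed diffeomorphisms.

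Let $\Theta:X\to M$ be the resulting homeomorphism, and $g$ the induced metric. Then $\Theta$ maps $\{s\le s_0\}$ onto the balls of radius $s_0$ about the barycentres. For $(p,q)\in U$ we have
\begin{equation}\label{warp}
g=p^2g_-+q^2g_++dp^2+dq^2,
\end{equation}
where $g_\pm$ are the metrics of the unit spheres of $\Gamma^\pm$.

Let $\Delta'$ be the polytope obtained by imposing $s\ge s_0$ at every vertex of $\Delta$, and let $X'$ be the part of $X$ over it. In each cell of $X'$, the new facets are orthogonal to all the facets they meet.

\smallskip
\emph{Step 2. The cuts.}
We divide $\Delta'$ by finitely many successive cuts, each made in one of the pieces already obtained. Before a cut we may replace the piece by a diffeomorphic polytope. A facet of a piece is \emph{marked} if it is not contained in a facet of $\Delta$. A \emph{slab} is a piece diffeomorphic to some $D_0\times[0,1]$ with both ends marked. The part of $X$ over a slab is a product $Y\times[0,1]$.

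First cut along the hyperplanes $\sum i\lambda_i=j+\frac12$, for $0\le j<d$. The piece at the $j$-th vertex is given by $|q-p|\le\frac12$ and $s\ge s_0$. For $j=0$ and $j=d$ it is a slab.

For $0<j<d$ put $\xi=(\lambda_i/p)_{i<j}$ and $\zeta=(\lambda_i/q)_{i>j}$. These range over simplices $\Delta^-$ and $\Delta^+$. Cut along $s=\frac34$, and note that $s\ge1$ on the facet $\lambda_j=0$. The part $s\ge\frac34$ is a slab with $t=q-p$. Its other coordinates are $\xi$, $\zeta$ and $s$, the last rescaled to run over a fixed interval.

Cut the part $s\le\frac34$ along $q=s_0/4$ and then along $p=s_0/4$. The piece $q\le s_0/4$ is a slab: its base has coordinates $\xi$ and $(\lambda_i)_{i>j}$, and $p$ runs from $s_0-q$ to $\frac12+q$. The same holds for $p\le s_0/4$. What remains is $\Delta^-\times\Delta^+\times Q$, where $Q$ is the hexagon
$$p,q\ge s_0/4,\qquad |q-p|\le\tfrac12,\qquad s_0\le p+q\le\tfrac34 .$$
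All its sides give marked facets, and $U\subset Q$.

Place in $U$ a small similar copy of the hexagon $\Omega$ of Lemma \ref{hex}, and number the sides of both hexagons in the same cyclic order. Extend side $1$ of $\Omega$ to a smooth arc which joins sides $6$ and $2$ of $Q$ transversally and separates $\Omega$ from side $1$. This cuts off a quadrilateral and leaves a hexagon containing $\Omega$. In that hexagon do the same with side $2$, and so on, extending a side only at an end which is not already on the boundary. Each arc is a straight chord for a suitable identification of the current hexagon with a convex one.

These six cuts produce six slabs and leave the piece $H_j=\Delta^-\times\Delta^+\times\Omega$. By \eqref{warp} and Lemmas \ref{basic} and \ref{hex}, the part of $X$ over $H_j$ is good. Near $H_j$, every cut is exactly orthogonal to the facets it meets, by \eqref{warp} and because the angles of $\Omega$ are right.

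\smallskip
\emph{Step 3. The complex $X'$ is good.}
Consider any piece occurring in Step 2, and a sequence of metrics $g_n$ on the part of $X$ over it. Call the sequence \emph{admissible} if:
\begin{enumerate}
\item[(a)] its distortion is bounded;
\item[(b)] in all cells, the angles between a marked facet and the other facets tend uniformly to $\pi/2$;
\item[(c)] each $g_n$ equals $g$ over some neighbourhood of the $H_j$.
\end{enumerate}
We claim that for an admissible sequence there is $C$ such that $g_n$ is $C$-good for all large $n$. For a slab this is Lemma \ref{slab}, and for $H_j$ it follows from (c). So it suffices to prove the claim for a piece when it is known for the two parts into which that piece is cut.

Let $Y\times I$ be the neighbourhood of the cut. Apply Lemma \ref{defect}(2) to the metric independent of $t$ which agrees with $g_n$ at $t=0$, taking for $E$ the intersection of the cut with the $H_j$. We obtain functions $u_n(y)$ which vanish near $E$, have differentials bounded independently of $n$, and are as small as we please.

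Choose a cutoff $\eta_n(t)$, equal to $1$ near $0$, with support so small that $\eta_nu_n$ vanishes near the $H_j$. The neighbourhood of $E$ on which $u_n$ vanishes can be fixed first, so we may choose $\eta_n$ before $\delta$. For $\delta$ small enough, the maps
$$\theta_n(y,t)=(y,\,t-\eta_n(t)u_n(y))$$
are uniformly bilipschitz diffeomorphisms, and the defect of $t$ on $Y$ for $\theta_n^*g_n$ tends to zero. A diffeomorphism does not change the set of angles between the old facets. Therefore $\theta_n^*g_n$ restricts to admissible sequences on both parts. By assumption and Lemma \ref{glue}, the metrics $\theta_n^*g_n$, and hence the $g_n$, are $C'$-good for a fixed $C'$ and large $n$.

This proves the claim. The constant sequence $g$ on $X'$ is admissible, so $X'$ is $C$-good for some $C$.

\smallskip
\emph{Step 4. Filling the balls.}
Take a mesh on $X'$ of small error and small size $h$. Extend it to a triangulation of $X$ by coning from the removed vertices. Map the vertices to $M$ by $\Theta$, and extend affinely.

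On the simplices of the mesh this is a straightening. The base of a cone becomes a small simplex of bounded shape inscribed in a sphere about the apex. It is nearly tangent to the sphere, so the cone is nondegenerate and correctly oriented. By Lemma \ref{secant} we obtain a triangulation of $M$.

Enlarge $M$ by $1/h$, so that the spheres have radius $R=s_0/h$. Let $\phi$ be the paraboloid with values $f^2/4C$ at the vertices of the mesh and $R^2-2R$ at the apices. By Lemma \ref{open}(2), it is centred on the simplices of the mesh, with a bound independent of $h$.

Consider a cone with base $\sigma$ and apex at the origin. On it
$$\phi(z)=|z|^2-2\langle b,z\rangle+R^2-2R$$
for a point $b$ of its linear span. Evaluating at the centre $c_\sigma$, where $\phi=O(1)$ and $|c_\sigma|^2=R^2+O(1)$, we get
$$\langle b,c_\sigma\rangle=R^2-R+O(1).$$
Also $b=c_\sigma-\rho\nu$ for some $\rho$, where $\nu$ is the outer unit normal of the base. The circumradius of $\sigma$ is bounded, so $\langle\nu,c_\sigma\rangle=R+O(1/R)$ and $\nu=c_\sigma/R+O(1/R)$. Hence $\rho=1+O(1/R)$ and
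$$b=(1-1/R)\,c_\sigma+O(1/R).$$
The point $(1-1/R)c_\sigma$ lies in the cone, at a distance from the boundary which is bounded below independently of $R$. So for a fixed small $h$, the paraboloid $\phi$ is centred on the whole triangulation, with some bound. Lemma \ref{open}(1) gives a potential on the derived subdivision, and scaling back by $h$ proves $(T_d)$.
\end{proof}

\subsection{The spherical and hyperbolic cases}
Now let the cells of $M$ be convex spherical polytopes, each contained in an open hemisphere, or compact convex hyperbolic polytopes. In these geometries a simplex is an orthoscheme if, for some order of its vertices, the faces $[v_0,\dots,v_i]$ and $[v_i,\dots,v_k]$ are orthogonal for every $i$.

\begin{theorem}
Every finite spherical or hyperbolic complex has a geodesic triangulation by orthoschemes.
\end{theorem}
\begin{proof}
After a barycentric subdivision, $M$ is a complex over a simplex. We parametrize each simplex by projecting $\sum\lambda_iv_i$ radially to the sphere or the hyperboloid. Linear triangulations are then geodesic. By Theorem \ref{main} and Lemma \ref{basic}(3), $M$ is good.

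Take a mesh of small error and small size $h$, and let $\phi$ be the centred paraboloid given by Lemma \ref{open}(2) for its flat metric. Let $k=1$ in the spherical case and $k=-1$ in the hyperbolic case. On the linear span of each simplex $F$ of the mesh, take the linear form $l$ with $l(u)=1-kh^2\phi(u)/2$ at each vertex $u$. These forms agree on common faces.

Let $u_i$ be the vertices of $F$, and $d_{ij}$ their distances. At the radial projection of $\sum\mu_iu_i$, where $\mu_i\ge0$ and $\sum\mu_i=1$, we have
$$2k(1-l)=h^2\sum_i\mu_i\phi(u_i)-\sum_{i<j}\mu_i\mu_jd_{ij}^2+O(h^4)=h^2\phi(\mu)+O(h^4).$$
So for small $h$ the function $k(1-l)$ attains its minimum on each simplex $F$ at an interior point $b_F$. It follows that, on the span of $F$, the form $l$ is a nonzero multiple of the scalar product with $b_F$.

Thus for $G\subset F$ the point $b_G$ is the foot of the perpendicular from $b_F$ to $G$. For a chain $F_0\subset\dots\subset F_m$, the face $[b_{F_i},\dots,b_{F_m}]$ is therefore orthogonal to $F_i$, which contains $b_{F_0},\dots,b_{F_i}$. Hence the barycentric subdivision with vertices $b_F$ consists of orthoschemes.
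\end{proof}

\end{document}
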